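\documentclass[12pt,a4paper]{article}
\usepackage{amsthm,amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{condition}{Condition}[section]
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\tr}{\mathop{\mathrm{tr}}\nolimits}
\newcommand{\dist}{\mathop{\mathrm{dist}}\nolimits}

\begin{document}

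\title{Bounded density of states for the random displacement model with short-range scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Schr\"odinger operator in dimension two or three is considered whose potential consists of identical scatterers, one in each lattice cell. The scatterers are displaced independently, with bounded densities, from centres having an arbitrary joint distribution. We show that for every $E_0>0$, if the range of the scatterers is small enough, then a Wegner estimate linear in the volume and in the length of the energy interval holds on the whole of $[0,E_0]$. In particular, the integrated density of states is Lipschitz continuous there. Earlier Wegner estimates for the multidimensional displacement model were confined to the low end of the spectrum, and in the bulk only log-H\"older continuity was available. The centres are handled by conditioning. The main step of the proof shows that, with overwhelming probability, no solution of the Schr\"odinger equation of moderate growth exerts almost no force on all the scatterers in a large box.

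\medskip
\noindent\textit{MSC\,2020:} Primary 82B44; Secondary 35J10, 47B80, 60G55
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:1}

The \textit{random displacement model} is the operator
\begin{equation}\label{eq:rdm}
H=-\Delta+\sum_{n\in\ZZ^d}u(x-y_n),
\end{equation}
where $y_n$ is a random point near the lattice site $n$. It is a basic model of structural disorder, describing an electron in a crystal whose atoms are identical but out of place. One of the first questions about any random operator is whether it has a bounded \textit{density of states}. The finite-volume form of this property is the \textit{Wegner estimate} \cite{We}, which bounds the mean number of eigenvalues in an interval $I$ by a multiple of $|I|$ times the volume (see \cite{KM} for a survey).

When the randomness sits in the coupling constants of non-negative single-site potentials, the operator is monotone in each random parameter, and the optimal estimate holds at all energies \cite{CHK}. Displacing an atom raises the potential on one side and lowers it on the other, so \eqref{eq:rdm} has no such monotonicity. For $d\ge2$, Wegner estimates have been obtained in three regimes: at low energies in the semiclassical limit, by Klopp \cite{Klo}; near the bottom of the spectrum for small displacements, by Ghribi and Klopp \cite{GK}; and near the bottom of the spectrum for reflection-symmetric $u$, by Klopp, Loss, Nakamura and Stolz \cite{KLNS} (see also \cite{KLNS2}). In each case the eigenvalues under study move monotonically along a suitable vector field in the space of displacements. The estimates of \cite{GK,KLNS} involve $|I|^\alpha$ with $\alpha<1$, and it is remarked in \cite{GK} that the exponent $1$ is to be expected although no proof was known. In the bulk of the spectrum no such vector field is known. There the best result we are aware of is the theorem of Bourgain and Klein \cite{BKl}, valid for all bounded potentials, which gives the modulus of continuity $(\log1/|I|)^{-1/4}$ for $d=2$ and $(\log1/|I|)^{-1/8}$ for $d=3$.

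We describe the scatterers in the framework of Bogachev and Daletskii \cite{BD} for cluster point processes. They represent such a process as the projection of a marked configuration of ``centres'' and transform the marks alone. In this way regularity of the clusters passes to the whole process, whatever the distribution of the centres. They use this to prove quasi-invariance and integration-by-parts formulae. Here this framework allows us to include arbitrary centres, by conditioning on them.

In the present paper we prove the linear Wegner estimate for \eqref{eq:rdm} in dimensions $2$ and $3$, on any prescribed energy range $[0,E_0]$, for scatterers of any given height and sufficiently short range (Theorem~\ref{th:main}). The displacements may be arbitrarily small, no symmetry is assumed, and the centres are arbitrary. It should be stressed that the admissible range depends on $E_0$: the problem for scatterers of arbitrary size is not settled here.

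The derivative of an eigenvalue with respect to $y_n$ is, up to sign, the force that the eigenfunction exerts on the $n$-th scatterer. We never determine the sign of any force. Instead, we show that the forces cannot all be small. In a box of side $\rho$ there are about $\rho^d$ forces, whereas the relevant solutions are described by far fewer parameters, so that the equilibrium equations are overdetermined. The main work is to prove that enough of these equations are independent. A lower bound on a single force is then converted into a linear Wegner estimate by counting level crossings.

Several ingredients are borrowed. Differentiation of eigenvalues in non-monotone random parameters goes back to \cite{Klo,HK}, and a lower bound on their gradient was used for random magnetic fields in \cite{EH}. Quantitative unique continuation, and the counting of solutions by their order of vanishing, come from \cite{BKe,BKl}. Union bounds over nets are used as in \cite{RV,DS}, and dominant cells as in \cite{RMV}. The Green function in Section~\ref{sec:3.2} is Faddeev's \cite{Fa}, in a periodic form related to \cite{Ha}.

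The paper is organised in the following way. Section~\ref{sec:2} introduces the model and states the results. In Section~\ref{sec:3} we study the response of the forces to displacements, and in Section~\ref{sec:4} we rule out force-free solutions. The proof of the main theorem is completed in Section~\ref{sec:5}, and examples are given in Section~\ref{sec:6}. The Appendix contains the unique continuation theorem that we use and the proof of some kernel estimates.

\section{Cluster measures and random operators}\label{sec:2}

\subsection{General setup}\label{sec:2.1}

Throughout, $d\in\{2,3\}$. Fix $a\in(0,\frac12)$ and put
\[
U_n:=n+[-\tfrac12,\tfrac12)^d,\qquad P_n:=n+[-a,a]^d,\qquad n\in\ZZ^d.
\]
Let $\xi=(\xi_n)$, $\xi_n\in U_n$, be a random configuration of centres with an arbitrary distribution $\mu$. To each centre we attach a one-point cluster $y_n$ with distribution $\nu_{\xi_n}$, where $\xi_n\mapsto\nu_{\xi_n}$ is measurable. Following \cite{BD}, we work with the skew product
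\begin{equation}\label{eq:skew}
\hat\mu(\rd\xi\times\rd\by):=\bigotimes_{n}\nu_{\xi_n}(\rd y_n)\,\mu(\rd\xi),\qquad \by=(y_n).
\end{equation}
The distribution of the scatterers is the image of $\hat\mu$ under $(\xi,\by)\mapsto\{y_n\}$.

\begin{condition}\label{cond:1}
There is $\vartheta<\infty$ such that, for $\mu$-a.a.\ $\xi$ and all $n$, the measure $\nu_{\xi_n}$ is concentrated on $P_n$ and has a density bounded by $\vartheta$.
\end{condition}

\begin{condition}\label{cond:2}
The single-site potential is $u(x)=u^*(x/r)$, where the profile $u^*\in C^3(\RR^d)$ is non-negative, not identically zero and supported in the closed unit ball, and all sets $\{u^*>t\}$, $t>0$, are convex.
\end{condition}

For instance, $u^*$ may be radial and non-increasing. We always assume that $r\le\frac12(\frac12-a)$, and write
\[
u_n:=u(\cdot-y_n),\qquad S_n:=\overline{B}(y_n,r)\subset U_n,\qquad V:=\sum\nolimits_n u_n.
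\]
Let $\Lambda_L$ be the union of the cells $U_n$, $n\in\{1,\dots,L\}^d$, and let $H_L$ be the operator $-\Delta+V$ in $L^2(\Lambda_L)$ with periodic boundary conditions.

\subsection{The Wegner estimate}\label{sec:2.2}

\begin{theorem}\label{th:main}
Suppose that Conditions \ref{cond:1} and \ref{cond:2} hold, and let $E_0>0$. There is $r_0=r_0(d,a,\vartheta,u^*,E_0)>0$ with the following property. For each $r\in(0,r_0]$ there are constants $C,c>0$, independent of $\mu$, such that
\begin{equation}\label{eq:wegner}
\EE\tr\one_I(H_L)\le C\,|I|\,L^d+C\re^{-cL^d}
\end{equation}
for all $L\ge1$ and all intervals $I\subset[0,E_0]$.
\end{theorem}

If the field $(y_n-n)$ is stationary and ergodic, then the integrated density of states $N$ exists, and $N(E)=\lim_{L}L^{-d}\,\EE\tr\one_{(-\infty,E]}(H_L)$ at its continuity points (see \cite{KM}). These points are dense, $N$ is monotone and $H_L\ge0$. Hence \eqref{eq:wegner} gives the following.

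\begin{corollary}\label{cor:ids}
In the stationary ergodic case, for $r\le r_0$ the function $N$ is Lipschitz continuous on $(-\infty,E_0)$. Thus the density of states exists and is bounded there.
\end{corollary}

By \eqref{eq:skew}, it is enough to prove \eqref{eq:wegner} conditionally on the centres, with constants that do not depend on them. So from now on the marks $y_n\in P_n$ are independent, with densities bounded by $\vartheta$. All functions on physical space are real.

\section{Forces and their linear response}\label{sec:3}

\subsection{Tame solutions}\label{sec:3.1}

For an even integer $\rho$ put
\[
Q:=\ZZ^d\cap(\rho,2\rho]^d,\qquad \Omega:=(-50\rho-\tfrac12,\,50\rho+\tfrac12)^d,\qquad \Gamma:=\exp(\rho^{7/5}).
\]
Parameters will be fixed in the order $\kappa,\tau,r,\rho$, with $\kappa$ and $r$ small and $\tau$ and $\rho$ large. As $\rho$ comes last, factors such as $\re^{C\rho}$ and $\exp(C\rho^{4/3}\log\rho)$ are smaller than any fixed positive power of $\Gamma$.

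\begin{definition}\label{def:tame}
A function $\psi\in L^2(\Omega)$ is a \textit{tame solution} if $(-\Delta+V-E)\psi=0$ in $\Omega$ for some $E\in[0,E_0]$, and
\[
\|\psi\|_{L^2(U_0)}=1,\qquad \|\psi\|_{L^2(\Omega)}\le\exp(\rho^{4/3}).
\]
\end{definition}

For a square-integrable function $\varphi$ and $1\le k\le d$, define the \textit{forces} (we ignore the conventional sign)
\begin{equation}\label{eq:force}
F_{nk}(\by,\varphi):=-\int(\partial_ku_n)\,\varphi^2\,\rd x,
\end{equation}
and let $F(\by,\varphi)$ be the vector of those with $n\in Q$.

Apply Theorem~\ref{th:ucp} with $\Theta=U_0$ and a ball on which $u_n\ge\frac12\max u^*$. It shows that, for large $\rho$, every tame solution satisfies
\begin{equation}\label{eq:lower}
\int u_n\psi^2\ge\exp(-C\rho^{4/3}\log\rho)\ge\Gamma^{-1},\qquad n\in Q.
\end{equation}

\subsection{An inverse modulo a subspace of small dimension}\label{sec:3.2}

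For $E\in[0,E_0]$, the operator $\mathcal{L}_E:=\re^{-2x_1}(-\Delta-E)\,\re^{2x_1}$ has the symbol
\[
s(p)=|p|^2-4-E-4\mathrm{i}p_1.
\]
The exponential weight is introduced in order to make the zero set of the symbol have codimension two:
\begin{equation}\label{eq:codim}
|\{p:|s(p)|\le t\}|\le Ct^2,\qquad 0<t\le2.
\end{equation}
In particular, $1/s$ is locally integrable. Let $t_E$ be its inverse Fourier transform, and put $K_E:=(\partial_1+2)^2t_E$. We shall need this kernel on the compact set $D:=-e_1+[-2a,2a]^d$, which does not contain the origin.

Split $Q$ into the $\rho^d/2$ \textit{pairs} $(n,n+e_1)$ with $n_1$ odd. Note that $y_n-y_{n+e_1}\in D$.

\begin{lemma}\label{lm:regular}
There is $c_1=c_1(d,a,\vartheta,E_0)>0$ such that, with probability at least $1-C\re^{-c\rho^d}$, the following holds. For every $E\in[0,E_0]$, at least $0.4\,\rho^d$ pairs satisfy $|K_E(y_n-y_{n+e_1})|\ge c_1$.
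\end{lemma}

Configurations with this property will be called \textit{regular}.

\proof
The function $G=\re^{2x_1}t_E$ is a fundamental solution of $-\Delta-E$, and $K_E=\re^{-2x_1}\partial_1^2G$. Hence $K_E$ is real analytic on the connected set $\RR^d\setminus\{0\}$. It is unbounded near the origin, so its zero set is null. Moreover, $K_E(x)$ is continuous on $[0,E_0]\times D$ (see Appendix~\ref{ap:2}).

The measure of $\{x\in D:|K_E(x)|\le t\}$ is therefore upper semicontinuous in $E$ and decreases to $0$ as $t\downarrow0$. By Dini's theorem, for some $t=2c_1$ it is at most $1/(10\vartheta)$ for all $E$. Thus, for fixed $E$, the pairs satisfy $|K_E(y_n-y_{n+e_1})|>2c_1$ independently, each with probability at least $0.9$. It remains to apply Hoeffding's inequality at a finite set of energies, so dense that each $K_E$ is uniformly within $c_1$ on $D$ of one of the selected kernels.
\endproof

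Identify $\Omega$ with a torus, and let $H^{\pm1}$ be the Sobolev spaces on it. Fix a smooth radial function $\chi$ on $\mathbb{C}$ with $0\le\chi\le1$, equal to $1$ for $|z|\le1$ and to $0$ for $|z|\ge2$. For $\kappa\in(0,1)$, let $T$ be the Fourier multiplier on the torus with symbol $(1-\chi(s/\kappa))/s$. Its convolution kernel $t$ is real. Put
\[
K:=(\partial_1+2)^2t,\qquad w_{nm}:=(1+\dist(n,m))^{-d-1},
\]
the distance being taken on the torus. The next lemma is proved in Appendix~\ref{ap:2}.

\begin{lemma}\label{lm:kernel}
For $\rho\ge\rho(\kappa)$ the following statements hold, with $C$ and $C_1$ depending only on $d,a,E_0$.
\begin{enumerate}
\item[\rm(a)] $\|T\|_{H^{-1}\to H^1}\le C/\kappa$, and $\mathcal{L}_ET=1-\Pi$, where $\Pi$ has rank at most $C_1\kappa^2\rho^d$.
\item[\rm(b)] If $n\ne m$, $x\in S_n$ and $x'\in S_m$, then $|\partial^\alpha t(x-x')|\le C_\kappa w_{nm}$ for $|\alpha|\le4$.
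\item[\rm(c)] $|K-K_E|\le C\kappa$ on $D$. For disjoint sets $A,A'\subset Q$, the matrix $(K(y_n-y_m))_{n\in A,\,m\in A'}$ has norm at most $C/\kappa$.
\end{enumerate}
\end{lemma}

By H\"older's inequality and the embedding $H^1(U_n)\subset L^4(U_n)$, we have $\|f\|_{L^2(S_n)}\le Cr^{1/2}\|f\|_{H^1(U_n)}$. Consequently, with $S:=\bigcup_nS_n$,
\begin{equation}\label{eq:small}
\|\one_Sf\|_2\le Cr^{1/2}\|f\|_{H^1},\qquad \|\one_Sf\|_{H^{-1}}\le Cr^{1/2}\|\one_Sf\|_2.
\end{equation}
So $\|V\|_{H^1\to H^{-1}}\le Cr$, and for $r$ small compared with $\kappa$ we may define
\begin{equation}\label{eq:TV}
T_V:=T(1+VT)^{-1}=T-TVT_V,\qquad \|T_V\|_{H^{-1}\to H^1}\le C/\kappa.
\end{equation}
Then $(\mathcal{L}_E+V)T_V=1-\Pi(1+VT)^{-1}$. The operator
\[
\cG=\cG_{\by,E}:=\re^{2x_1}T_V\,\re^{-2x_1}
\]
has norm at most $\Gamma$ in $L^2(\Omega)$, and
\begin{equation}\label{eq:inverse}
(-\Delta+V-E)\,\cG f-f\in\mathcal{W}:=\re^{2x_1}\mathop{\mathrm{Ran}}\Pi,\qquad \dim\mathcal{W}\le C_1\kappa^2\rho^d.
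\end{equation}

\subsection{The rank of the response matrix}\label{sec:3.3}

For $\varphi\in L^2(\Omega)$ put $b_{nk}=b_{nk}(\by,\varphi):=(\partial_ku_n)\varphi$. Define the \textit{response matrix} $\sA=\sA(\by,E,\varphi)$, of order $d\rho^d$, by
\begin{equation}\label{eq:A}
\sA_{nk,\,ml}:=\delta_{nm}\int(\partial_k\partial_lu_n)\,\varphi^2-2\langle b_{nk},\cG_{\by,E}\,b_{ml}\rangle,\qquad n,m\in Q.
\end{equation}
We shall see in Section~\ref{sec:4} that it is the derivative of the forces with respect to the marks. The next statement is the core of the paper. The point is that its bound is of order $\kappa$, while the dimension in \eqref{eq:inverse} is of order $\kappa^2$.

\begin{proposition}\label{pr:rank}
There is $c_2=c_2(d,a,\vartheta,E_0)>0$ such that, for every sufficiently small $\kappa$, the following holds for $r\le r(\kappa)$ and large $\rho$. Let $\by$ be regular, let $\psi$ be a tame solution with $\max_{n\in Q,\,k}|F_{nk}(\by,\psi)|\le\Gamma^{-2}$, and let $E'\in[0,E_0]$. Then $\sA(\by,E',\psi)$ has at least $c_2\kappa\rho^d$ singular values not smaller than $\Gamma^{-3}$.
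\end{proposition}

\proof
Let $E$ be the energy of $\psi$, and let $\tau\ge2E_0+1$ be a parameter. Call a site $n\in Q$ \textit{fast} if
\[
\int u_n|\nabla\psi|^2\ge\tau\int u_n\psi^2,
\]
and \textit{slow} otherwise. Put $\omega_n^\pm(x):=\exp(\pm2(x-y_n)_1)$, which is $1+O(r)$ on $S_n$. We shall use the identities
\begin{gather}
\label{eq:conj}
\langle b_{nk},\cG b_{ml}\rangle=\re^{2(y_n-y_m)_1}\langle\omega_n^+b_{nk},\,T_V\,\omega_m^-b_{ml}\rangle,\\
\label{eq:split}
\omega_n^\pm b_{nk}=\partial_k(\omega_n^\pm u_n\psi)-u_n\psi\,\partial_k\omega_n^\pm-\omega_n^\pm u_n\,\partial_k\psi.
\end{gather}
Passing to a submatrix does not increase the singular values, so it suffices to exhibit one suitable submatrix of $\sA$.

\smallskip
\textit{Case 1: at least $\rho^d/10$ sites are fast.} For a fast site put $\alpha_n^2:=\int u_n|\nabla\psi|^2$. By the equation,
\[
\int(\Delta u_n)\psi^2=\int u_n\Delta(\psi^2)=2\int u_n\bigl(|\nabla\psi|^2+(u_n-E)\psi^2\bigr)\ge\alpha_n^2.
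\]
Choose $k(n)$ with $\int(\partial_{k(n)}^2u_n)\psi^2\ge\alpha_n^2/d$, and put $f_n^\pm:=\omega_n^\pm b_{nk(n)}/\alpha_n$. We have
\[
\|u_n\psi\|_2\le C\tau^{-1/2}\alpha_n,\qquad \|u_n\nabla\psi\|_2\le C\alpha_n.
\]
The supports being disjoint, \eqref{eq:split} and \eqref{eq:small} give, for any vector $v$ indexed by the fast sites,
\[
\Bigl\|\sum\nolimits_nv_nf_n^\pm\Bigr\|_{H^{-1}}\le C(\tau^{-1/2}+r^{1/2})\,|v|.
\]
Consider the principal submatrix of $\sA$ with indices $(n,k(n))$, and divide its $(n,m)$ entry by $\alpha_n\alpha_m\re^{2(y_n-y_m)_1}$. By \eqref{eq:conj} and \eqref{eq:TV}, the result is a diagonal matrix with entries at least $1/d$, plus a matrix of norm at most $C(\tau^{-1}+r)/\kappa$. Fix $\tau=\tau(\kappa)$ and then take $r$ small, so that this norm is at most $1/(2d)$. All singular values of the normalised matrix are then at least $1/(2d)$. Since $\alpha_n^2\ge\Gamma^{-1}$ by \eqref{eq:lower}, and the exponential factors lie between $\re^{-C\rho}$ and $\re^{C\rho}$, the claim follows in this case.

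\smallskip
\textit{Case 2: fewer than $\rho^d/10$ sites are fast.} By regularity, there are at least $0.3\,\rho^d$ pairs which consist of slow sites and satisfy $|K_{E'}(y_n-y_{n+e_1})|\ge c_1$. Let $A$ be the set of their first sites and $A':=A+e_1$. The rest of the proof has three steps. In the first two, constants may depend on $\kappa$ and $\tau$, but not on $r$ or $\rho$.

\smallskip
\textit{Step 1: a slow site responds as a dipole.} Let $n$ be slow, and put
\[
\beta_n:=\int u_n\psi,\qquad \bar\psi:=\beta_n\Big/\!\int u_n.
\]
By Condition~\ref{cond:2}, $u_n(x)u_n(x')\le u_n(z)\max u^*$ for every $z$ on the segment $[x,x']$. Expressing $\psi(x)-\psi(x')$ as an integral along this segment, we get
\[
\iint u_n(x)u_n(x')\bigl(\psi(x)-\psi(x')\bigr)^2\rd x\,\rd x'\le Cr^{d+2}\int u_n|\nabla\psi|^2.
\]
The left-hand side equals $2\int u_n\cdot\int u_n(\psi-\bar\psi)^2$. Hence
\begin{equation}\label{eq:poincare}
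\int u_n(\psi-\bar\psi)^2\le Cr^2\int u_n|\nabla\psi|^2\le Cr^2\int u_n\psi^2.
\end{equation}
For small $r$ it follows that $\int u_n\psi^2\le2\bar\psi\beta_n\le Cr^{-d}\beta_n^2$, and so
\begin{equation}\label{eq:norms}
\|u_n\psi\|_2+\|u_n\nabla\psi\|_2\le Cr^{-d/2}|\beta_n|,\qquad
\|u_n\psi\|_1+\|u_n\nabla\psi\|_1\le C|\beta_n|.
\end{equation}
Next, $F_{n1}=2\int u_n\psi\,\partial_1\psi$, and $|F_{n1}|\le r\int u_n\psi^2$ by the hypothesis and \eqref{eq:lower}. Together with \eqref{eq:poincare}, this gives
\[
\Bigl|\bar\psi\int u_n\partial_1\psi\Bigr|\le\tfrac12|F_{n1}|+\int u_n|\psi-\bar\psi|\,|\partial_1\psi|\le Cr\int u_n\psi^2\le Cr|\bar\psi\beta_n|.
\]
Thus $|\int u_n\partial_1\psi|\le Cr|\beta_n|$.

Now put $f_n^\pm:=\omega_n^\pm b_{n1}/\beta_n$. From \eqref{eq:split}, \eqref{eq:norms} and the last bound we obtain, for $\zeta\in C^2(S_n)$,
\begin{equation}\label{eq:dipole}
\|f_n^\pm\|_{H^{-1}}\le Cr^{-d/2},\qquad
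\bigl|\langle f_n^\pm,\zeta\rangle+(\partial_1\zeta\pm2\zeta)(y_n)\bigr|\le Cr\|\zeta\|_{C^2(S_n)}.
\end{equation}
Applying this in both variables and using Lemma~\ref{lm:kernel}(b), we find that
\begin{equation}\label{eq:dd}
\langle f_n^+,Tf_m^-\rangle=-K(y_n-y_m)+O(rw_{nm}),\qquad n\in A,\ m\in A'.
\end{equation}

\smallskip
\textit{Step 2: multiple scattering is negligible.} Let $v$ be a vector supported on $A'$, and put $\phi:=T_V\sum_mv_mf_m^-$. By \eqref{eq:TV},
\begin{equation}\label{eq:ms}
\phi=\sum_{m\in A'}v_mTf_m^--\sum_mT(u_m\phi),
\end{equation}
the last sum running over all cells of $\Omega$. With $z_m:=r^{-d/2}\|\phi\|_{L^2(S_m)}$ we have
\[
\|u_m\phi\|_1\le Cr^dz_m,\qquad \|u_m\phi\|_{H^{-1}}\le Cr^{(d+1)/2}z_m.
\]
Estimate \eqref{eq:ms} on $S_n$. For the terms with $m=n$ use \eqref{eq:small} and Lemma~\ref{lm:kernel}(a), and for the others use Lemma~\ref{lm:kernel}(b). This yields
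\begin{equation}\label{eq:z}
z_n\le Cr^{1/2-d}|v_n|+Crz_n+C\sum_{m\ne n}w_{nm}\bigl(|v_m|+r^dz_m\bigr).
\end{equation}
The matrix $(w_{nm})$ is bounded in $\ell^2$ uniformly in $\rho$. So for small $r$ we obtain $r^d|z|\le Cr^{1/2}|v|$. Since $v$ vanishes on $A$, a second use of \eqref{eq:z} gives $|z\one_A|\le C|v|$.

Now pair \eqref{eq:ms} with $f_n^+$, $n\in A$. By \eqref{eq:dipole} and \eqref{eq:dd},
\[
\Bigl|\langle f_n^+,\phi\rangle+\sum_{m\in A'}K(y_n-y_m)v_m\Bigr|
\le C\sum_{m\ne n}w_{nm}\bigl(r|v_m|+r^dz_m\bigr)+Cr^{1/2}z_n.
\]
The right-hand side has $\ell^2(A)$-norm at most $Cr^{1/2}|v|$. In other words, the matrix
\[
Z:=\bigl(\langle f_n^+,T_Vf_m^-\rangle\bigr)_{n\in A,\,m\in A'}
\]
differs from $-(K(y_n-y_m))$ by at most $Cr^{1/2}$ in norm.

\smallskip
\textit{Step 3: counting singular values.} Take $\kappa$ small, and then $r$ small. By Step 2 and Lemma~\ref{lm:kernel}(c),
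\[
|Z_{n,n+e_1}|\ge c_1/4\quad(n\in A),\qquad \|Z\|\le C'/\kappa,
\]
where $C'$ does not depend on $\kappa$ or $\tau$. The first bound shows that the sum of the singular values of $Z$ is at least $c_1|A|/4$. If $\ell$ of them exceed $c_1/8$, then
\[
c_1|A|/4\le\ell C'/\kappa+c_1|A|/8,
\]
whence $\ell\ge c_1\kappa|A|/(8C')$.

Finally, $A$ and $A'$ are disjoint, so by \eqref{eq:A} and \eqref{eq:conj}
\[
\sA_{n1,\,m1}=-2\beta_n\beta_m\,\re^{2(y_n-y_m)_1}Z_{nm},\qquad n\in A,\ m\in A'.
\]
Since $\beta_n^2\ge cr^d\,\Gamma^{-1}$, this submatrix has at least $\ell$ singular values not smaller than $\Gamma^{-3}$.
\endproof

\section{Absence of force-free solutions}\label{sec:4}

We now fix $\kappa$ so small that Proposition~\ref{pr:rank} applies and
\begin{equation}\label{eq:kappa}
24\,C_1\kappa\le c_2.
\end{equation}
This determines the number $r_0:=r(\kappa)$ of Theorem~\ref{th:main}. Fix $r\le r_0$; constants may depend on $r$ from now on. Put $\eta:=\Gamma^{-q}$, where $q\ge2$ is an absolute constant to be chosen below.

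\subsection{The number of parameters}\label{sec:4.1}

Let $\Theta$ be the union of the cells $U_n$, $n\in Q$. For given $\by$ and $E$, consider the closed subspace
\[
\mathcal{S}:=\{\varphi\in L^2(\Omega):(-\Delta+V-E)\varphi\in\mathcal{W}\}.
\]

\begin{lemma}\label{lm:net}
For large $\rho$, the ball of radius $\Gamma$ in $\mathcal{S}$ can be partitioned into at most $\eta^{-3M}$ classes of diameter at most $3\eta^2$ in $L^2(\Theta)$, where $M:=\frac43C_1\kappa^2\rho^d$.
\end{lemma}

\proof
The exact solutions form a subspace of $\mathcal{S}$ of codimension at most $\dim\mathcal{W}$. Near the point $x_0=(\frac12,\dots,\frac12)$ they satisfy $\Delta\varphi=-E\varphi$. Hence they are analytic there, and the lowest-order term of each Taylor expansion is a harmonic polynomial. It follows that the solutions with $\varphi(x)=O(|x-x_0|^J)$ form a closed subspace $\mathcal{S}_J$ of $\mathcal{S}$ whose codimension is at most $\dim\mathcal{W}+CJ^{d-1}$.

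Letting $\delta\to0$ in Theorem~\ref{th:ucp}, we obtain
\[
\|\varphi\|_{L^2(\Theta)}\le\exp(C\rho^{4/3}-cJ)\,\|\varphi\|_{L^2(\Omega)},\qquad \varphi\in\mathcal{S}_J.
\]
Choose $J$ of order $\rho^{7/5}$ so that the factor on the right is at most $\eta^2/\Gamma$. As $d\le3$, we have $J^{d-1}=o(\rho^d)$. Therefore the orthogonal complement $X$ of $\mathcal{S}_J$ in $\mathcal{S}$ has dimension at most $M$.

Partition the ball of radius $\Gamma$ in $X$ into at most $(C\Gamma/\eta^2)^M\le\eta^{-3M}$ sets of diameter at most $\eta^2$. Classifying the elements of $\mathcal{S}$ by their projections onto $X$ gives the required partition.
\endproof

\subsection{The covering argument}\label{sec:4.2}

Let $\mathfrak{B}_\rho$ be the set of configurations $\by$ for which there is a tame solution $\psi$ with
\begin{equation}\label{eq:free}
\max_{n\in Q,\,k}|F_{nk}(\by,\psi)|\le\eta^2.
\end{equation}
It depends only on the marks in $\Omega$. By weak compactness and interior elliptic regularity it is closed, and hence measurable.

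\begin{theorem}\label{th:force}
For a suitable absolute constant $q$ and all large even $\rho$,
\[
\PP(\mathfrak{B}_\rho)\le C\re^{-c\rho^d}.
\]
\end{theorem}

\proof
By Lemma~\ref{lm:regular}, we need only consider regular configurations. Fix the marks $y_n$, $n\notin Q$. Divide $[0,E_0]$ into at most $C\eta^{-2}$ intervals of length at most $\eta^2$. Cover $\prod_{n\in Q}P_n\subset\RR^{d\rho^d}$ by non-overlapping cubes of side $\eta$, with total volume at most $1$.

Fix one interval and one cube. Call a triple $(\by,E,\psi)$ \textit{exceptional} if $\by$ is a regular configuration in the cube, $E$ lies in the interval, and $\psi$ is a tame solution for $(\by,E)$ satisfying \eqref{eq:free}. If there are such triples, let $(\by^\circ,E^\circ)$ come from one of them, and let $V^\circ$, $\cG^\circ$, $\mathcal{S}^\circ$ be the corresponding objects. We write $O_*(x)$ for a quantity whose norm is at most $\Gamma^px$, where $p$ is an absolute constant that does not depend on $q$.

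\smallskip
\textit{Step 1: linearisation.} Let $(\by,E,\psi)$ be exceptional and $h:=\by-\by^\circ$. Then $(-\Delta+V^\circ-E^\circ)\psi=\sigma$, where
\[
\sigma:=(V^\circ-V+E-E^\circ)\psi=\sum_{n\in Q,\,k}h_{nk}\,b_{nk}(\by^\circ,\psi)+O_*(\eta^2).
\]
By \eqref{eq:inverse}, the function $\varphi:=\psi-\cG^\circ\sigma$ belongs to $\mathcal{S}^\circ$. Moreover $\psi-\varphi=O_*(\eta)$ in $L^2(\Omega)$, so $\|\varphi\|_2\le\Gamma$ if $q$ is large, and
\[
\psi=\varphi+\sum_{n\in Q,\,k}h_{nk}\,\cG^\circ b_{nk}(\by^\circ,\varphi)+O_*(\eta^2).
\]
Insert this in \eqref{eq:force} and expand $\partial_ku_n$ to first order in $h$, using $u\in C^3$. In view of \eqref{eq:A}, we get
\begin{equation}\label{eq:lin}
F(\by,\psi)=F(\by^\circ,\varphi)+\sA(\by^\circ,E^\circ,\varphi)\,h+O_*(\eta^2).
\end{equation}
The first two terms on the right depend on $\varphi$ only through its restriction to $\Theta$. They are quadratic in $\varphi$, and so Lipschitz in $L^2(\Theta)$, with constant $O_*(1)$, on the ball of radius $\Gamma$. Also, $\cG_{\by,E^\circ}-\cG^\circ=O_*(\eta)$ by the resolvent identity, whence
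\begin{equation}\label{eq:AA}
\sA(\by^\circ,E^\circ,\varphi)=\sA(\by,E^\circ,\psi)+O_*(\eta).
\end{equation}

\smallskip
\textit{Step 2: each class lies in a thin set.} Sort the exceptional triples according to the class of $\varphi$ in Lemma~\ref{lm:net}. In a non-empty class select a triple $(\by',E',\psi')$, and put $\sA':=\sA(\by',E^\circ,\psi')$. For any other triple of this class, subtract the two relations \eqref{eq:lin}. Using \eqref{eq:free} and \eqref{eq:AA}, we obtain
\[
|\sA'(\by-\by')|\le\Gamma^p\eta^2
\]
with an absolute constant $p$. Put $\ell:=\lceil c_2\kappa\rho^d\rceil$. By Proposition~\ref{pr:rank}, there is an $\ell\times d\rho^d$ matrix $\mathsf{U}$ with orthonormal rows such that
\begin{equation}\label{eq:slab}
|\mathsf{U}(\by-\by')|\le\Gamma^{p+3}\eta^2\le\tfrac12\eta^{3/2},
\end{equation}
provided that $q\ge2p+8$.

By the Cauchy--Binet formula, the squares of the maximal minors of $\mathsf{U}$ add up to $1$. So one of these minors is at least $2^{-d\rho^d}$ in modulus. Integrating first over the corresponding $\ell$ coordinates, we see that the set \eqref{eq:slab} occupies at most the fraction $2^{d\rho^d}\eta^{\ell/2}$ of the cube.

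\smallskip
\textit{Step 3: summation.} The joint density of the marks in $Q$ is at most $\vartheta^{\rho^d}$. Summing over classes, cubes and intervals, we bound the conditional probability of the regular part of $\mathfrak{B}_\rho$ by
\[
C\eta^{-2}\,(2^d\vartheta)^{\rho^d}\,\eta^{\ell/2-3M}.
\]
By \eqref{eq:kappa}, $\ell/2-3M\ge c_2\kappa\rho^d/3$. Since $\log(1/\eta)=q\rho^{7/5}$, the bound is at most $\re^{-\rho^d}$ for large $\rho$.
\endproof

\section{Averaging over the marks}\label{sec:5}

Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $H_L$, and let $(\psi_j)$ be a real orthonormal basis of eigenfunctions, chosen measurably in $\by$. We drop $\by$ from the notation for forces.

\subsection{Counting level crossings}\label{sec:5.1}

For a site $n$, a direction $k$ and $B\ge1$, put
\[
W_{nk}(B):=\sum_j\one_I(\lambda_j)\,|F_{nk}(\psi_j)|\,\one\bigl\{\|\psi_j\|_{H^1(U_n)}^2\le B\,|F_{nk}(\psi_j)|\bigr\}.
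\]

\begin{lemma}\label{lm:cross}
Whatever the other marks are, the mean of $W_{nk}(B)$ over $y_n$ is at most $CB^{d+1}|I|$.
\end{lemma}

\proof
The density of $y_n$ is bounded, so it suffices to integrate over a segment $t\mapsto y+te_k$ in $P_n$. Let $H(t)$ be the corresponding operator. Its derivative is the operator of multiplication by
\[
f_t:=-\partial_ku(\cdot-y-te_k).
\]
This function is supported in $U_n$ and is Lipschitz in $t$ in the uniform norm, and $F_{nk}(\psi)=\langle f_t\psi,\psi\rangle$.

The functions $\lambda_j(t)$ are Lipschitz, so for almost every $t$ they are all differentiable. We consider only such $t$. By first-order perturbation theory \cite{Ka}, the right derivatives of the $\lambda_j$ that meet at a multiple eigenvalue are the eigenvalues of the compression of $f_t$ to the eigenspace, in increasing order. The left derivatives are the same numbers in decreasing order. Hence the compression is scalar:
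\begin{equation}\label{eq:HF}
\langle f_t\psi_i,\psi_j\rangle=\lambda_j'(t)\,\delta_{ij}\qquad\text{if }\lambda_i(t)=\lambda_j(t).
\end{equation}
By the area formula, $\int W_{nk}(B)\,\rd t=\int_I\mathcal{N}(E)\,\rd E$, where $\mathcal{N}(E)$ is the number of pairs $(j,t)$ such that
\[
\lambda_j(t)=E,\qquad 0<\|\psi_j\|^2_{H^1(U_n)}\le B\,|\lambda_j'(t)|.
\]
We show that $\mathcal{N}(E)\le CB^{d+1}$. It is enough to count the pairs with $\lambda_j'(t)>0$, since the others are treated by changing the sign of $f_t$.

Suppose that $m$ such pairs have their times $t_1,\dots,t_m$ in an interval of length $\delta$. Let $g_1,\dots,g_m$ be the corresponding eigenfunctions, normalised in $H^1(U_n)$. Then $\langle f_{t_i}g_i,g_i\rangle\ge1/B$. If $t_i\ne t_j$, then self-adjointness and the equality of the eigenvalues give
\[
\int_{t_i}^{t_j}\langle f_tg_i,g_j\rangle\,\rd t=\langle(H(t_j)-H(t_i))g_i,g_j\rangle=0.
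\]
If $t_i=t_j$ and $i\ne j$, then $\langle f_{t_i}g_i,g_j\rangle=0$ by \eqref{eq:HF}. Thus the matrix $(\langle f_{t_1}g_i,g_j\rangle)$ has diagonal entries at least $1/B-C_2\delta$ and off-diagonal entries at most $C_2\delta$ in modulus.

Assume that $\delta\le1/(2C_2Bm)$. Then this matrix is bounded below by $1/(2B)$. Since $f_{t_1}$ is bounded, the Gram matrix $\mathsf{G}_0$ of the $g_i$ in $L^2(U_n)$ is bounded below by $c/B$. Their Gram matrix $\mathsf{G}_1$ in $H^1(U_n)$ has trace $m$. Orthonormalise the $g_i$ in $L^2(U_n)$ and compare with the sum of the first $m$ Neumann eigenvalues of $1-\Delta$ on the unit cube. This gives
\[
cm^{1+2/d}\le\tr(\mathsf{G}_0^{-1}\mathsf{G}_1)\le CBm,
\]
that is, $m\le C_3B^{d/2}$.

Now take $m=\lfloor C_3B^{d/2}\rfloor+1$ and $\delta=1/(2C_2Bm)$. We conclude that every interval of length $\delta$ contains fewer than $m$ pairs. The total number is therefore at most $m(1+1/\delta)\le CB^{d+1}$.
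\endproof

\subsection{Proof of Theorem \ref{th:main}}\label{sec:5.2}

Fix a large even $\rho_0$. Put $\rho_i:=100^i\rho_0$, and let $Q_i,\Omega_i,\Gamma_i,\eta_i$ be the objects associated with $\rho_i$. Let $i_*$ be the largest index with $100\rho_{i_*}+1\le L$. If there is none, then $L$ is bounded and \eqref{eq:wegner} follows from the estimate
\begin{equation}\label{eq:weyl}
\tr\one_{[0,E_0]}(H_L)\le CL^d,
\end{equation}
which holds because $V\ge0$. For a site $n$ of the torus $\Lambda_L$ and $i\le i_*$, denote by $\mathfrak{B}_i(n)$ the event $\mathfrak{B}_{\rho_i}$ translated to $n$. Let $\mathfrak{B}_{-1}(n)$ be the sure event.

\smallskip
\textit{Dominant cells.} For a normalised eigenfunction $\psi$, put $a_n(\psi):=\|\psi\|^2_{L^2(U_n)}$. Call $n$ \textit{dominant} for $\psi$ if
\[
\sum_m\re^{-\dist(n,m)}a_m(\psi)\le2\Sigma\,a_n(\psi),\qquad \Sigma:=\sum_{m\in\ZZ^d}\re^{-|m|}.
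\]
Summing the reverse inequality over the remaining sites shows that they carry at most half of the mass of $\psi$. Hence
\begin{equation}\label{eq:dom}
\tr\one_I(H_L)\le2\sum_nY_n,\qquad Y_n:=\sum_j\one_I(\lambda_j)\,a_n(\psi_j)\,\one\{n\text{ is dominant for }\psi_j\}.
\end{equation}

Suppose that $\lambda_j\in I$ and that $n$ is dominant for $\psi_j$. Then
\[
\|\psi_j\|^2_{L^2(n+\Omega_i)}\le C\re^{C\rho_i}a_n(\psi_j).
\]
So, after translation and division by $a_n(\psi_j)^{1/2}$, the function $\psi_j$ is a tame solution at every scale $\rho_i$, $i\le i_*$. If $\mathfrak{B}_i(n)$ does not occur, there are $m\in n+Q_i$ and $k$ such that
\[
|F_{mk}(\psi_j)|>\eta_i^2\,a_n(\psi_j).
\]
By the Caccioppoli inequality, $\|\psi_j\|^2_{H^1(U_m)}\le\Gamma_i\,a_n(\psi_j)$. Putting $B_i:=\Gamma_i\eta_i^{-2}$, we conclude that
\begin{equation}\label{eq:Y}
Y_n\le B_i\sum_{m\in n+Q_i}\sum_kW_{mk}(B_i)\qquad\text{outside }\mathfrak{B}_i(n).
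\end{equation}

\smallskip
\textit{Summation over scales.} Apply \eqref{eq:Y} at the first $i\ge0$ for which $\mathfrak{B}_i(n)$ does not occur, and use \eqref{eq:weyl} if there is no such $i\le i_*$. This gives
\[
Y_n\le\sum_{i=0}^{i_*}\one_{\mathfrak{B}_{i-1}(n)}\,B_i\sum_{m\in n+Q_i}\sum_kW_{mk}(B_i)+CL^d\,\one_{\mathfrak{B}_{i_*}(n)}.
\]
The set $Q_i$ lies outside $\Omega_{i-1}$, so the event $\mathfrak{B}_{i-1}(n)$ does not depend on $y_m$ for $m\in n+Q_i$. We may therefore average over $y_m$ first. By Lemma~\ref{lm:cross} and Theorem~\ref{th:force},
\[
\EE Y_n\le C|I|\sum_{i\ge0}\re^{-c\rho_i^d}\rho_i^d\,B_i^{d+2}+CL^d\re^{-cL^d}.
\]
The series converges, because $\log B_i=O(\rho_i^{7/5})$ and $d\ge2$. Inserting this in \eqref{eq:dom} and decreasing $c$, we obtain \eqref{eq:wegner} conditionally on the centres. The constants do not depend on the centres, so integration with respect to $\mu$ in \eqref{eq:skew} completes the proof. \qed

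\section{Examples}\label{sec:6}

\begin{example}
Let $\mu$ be the Dirac measure at $\ZZ^d$, and let $y_n-n$ be i.i.d.\ with a bounded density supported in $[-a,a]^d$. This is the usual random displacement model. For $r\le r_0$, Corollary~\ref{cor:ids} gives a bounded density of states below $E_0$, both at the bottom of the spectrum and in the bulk. The density of the displacements need not be symmetric or continuous, and its support may be arbitrarily small.
\end{example}

\begin{example}
Let $(\xi_n-n)$ be any stationary ergodic field with values in $[-a/2,a/2]^d$. It may be finitely valued, quasi-periodic or have long-range dependence. Let $y_n-\xi_n$ be independent of the centres, i.i.d.\ and uniform in a ball of radius at most $a/2$. Then Corollary~\ref{cor:ids} applies, with constants independent of the law of the centres. This is the spectral counterpart of the smoothing effect of clusters found in \cite{BD}.
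\end{example}

\begin{remark}
Three limitations of the result should be pointed out.
\begin{enumerate}
\item[(i)] The smallness of $r$ is essential to our proof of Proposition~\ref{pr:rank}, and we do not treat all energies at once for a fixed $r$. Sections~\ref{sec:4} and \ref{sec:5} use it only through that proposition and \eqref{eq:inverse}.
\item[(ii)] The restriction $d\le3$ comes from Lemma~\ref{lm:net}, which needs $\frac43(d-1)<d$, just as in \cite{BKl}.
\item[(iii)] We do not know whether the term $C\re^{-cL^d}$ in \eqref{eq:wegner} can be removed. It has no effect on the density of states.
\end{enumerate}
\end{remark}

\appendix
\section*{Appendix}

\section{Quantitative unique continuation}\label{ap:1}

The following is a special case of the theorem of Bourgain and Klein \cite[\S3.2]{BKl} (see also \cite[Theorem~2.1]{Kle}), which refines a result of \cite{BKe}.

\begin{theorem}\label{th:ucp}
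There are constants $m_d,\delta_d>0$ with the following property. Let $\Omega\subset\RR^d$ be open, and let $\psi\in L^2(\Omega)$ be a real solution of $\Delta\psi=W\psi$, where $W$ is real and $|W|\le W_0$. Let $\Theta\subset\Omega$ be a bounded measurable set with $\|\psi\|_{L^2(\Theta)}>0$, and let $x_0\notin\overline\Theta$. Suppose that $R:=\sup_{x\in\Theta}|x-x_0|\ge1$ and $B(x_0,10R)\subset\Omega$. Then, for $0<\delta\le\min\{\dist(x_0,\Theta),\delta_d\}$,
\[
\|\psi\|^2_{L^2(B(x_0,\delta))}\ge(\delta/R)^{\gamma}\,\|\psi\|^2_{L^2(\Theta)},\qquad
\gamma:=m_d\bigl(1+W_0^{2/3}\bigr)\Bigl(R^{4/3}+\log\frac{\|\psi\|_{L^2(\Omega)}}{\|\psi\|_{L^2(\Theta)}}\Bigr).
\]
\end{theorem}

In both of our applications, $R\le4\rho$, $|x_0|\le4\rho$ and $W_0=E_0+\max u^*$.

\section{Proof of Lemma \ref{lm:kernel}}\label{ap:2}

Put $\mathfrak{m}:=(1-\chi(s/\kappa))/s$. Let $\chi_0\in C_0^\infty(\RR^d)$ be equal to $1$ on a ball containing $\{|s|\le2\}$ for all $E\in[0,E_0]$. Then
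\begin{equation}\label{eq:lowhigh}
\mathfrak{m}=\chi_0\mathfrak{m}+(1-\chi_0)/s.
\end{equation}
The second term is a smooth symbol of order $-2$, independent of $\kappa$ and smooth in $E$. Its inverse Fourier transform is therefore smooth away from the origin, depends continuously on $E$ there, and decays rapidly with all its derivatives. By \eqref{eq:codim}, the functions $\chi_0/s$ are uniformly integrable, so they depend continuously on $E$ in $L^1$. This proves the continuity of $K_E(x)$ used in Lemma~\ref{lm:regular}.

(a) We have $|\mathfrak{m}(p)|\le C\kappa^{-1}(1+|p|^2)^{-1}$, which gives the norm bound. The operator $\Pi$ is the multiplier $\chi(s/\kappa)$. Its rank is at most the number of points of the dual lattice of the torus in the set $\{|s|\le2\kappa\}$. For $\rho\ge\rho(\kappa)$, this number is at most $C_1\kappa^2\rho^d$ by \eqref{eq:codim}.

(b) The function $\mathfrak{m}$ is a smooth symbol of order $-2$, uniformly in $E$. Its inverse Fourier transform $\check{\mathfrak{m}}$ is thus smooth and rapidly decaying away from the origin. By Poisson summation, $t$ is the periodisation of $\check{\mathfrak{m}}$. It remains to note that $\dist(S_n,S_m)\ge\frac12-a$ for $n\ne m$.

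(c) The difference $t_E-\check{\mathfrak{m}}$ has the Fourier transform $\chi(s/\kappa)/s$. This is supported in a fixed ball and has $L^1$-norm at most $C\kappa$, by \eqref{eq:codim}. The periodisation error on $D$ tends to zero as $\rho\to\infty$. Hence $|K-K_E|\le C\kappa$ on $D$ for $\rho\ge\rho(\kappa)$.

To bound the matrix, use \eqref{eq:lowhigh}. The second term contributes a matrix of norm at most $C$ by Schur's test, since $A\cap A'=\emptyset$. For the first term, choose a real $\chi_1\in C_0^\infty(\RR^d)$ equal to $1$ on the support of $\chi_0$. The sampling map
\[
\mathcal{R}:f\mapsto\bigl((\chi_1(-\mathrm{i}\nabla)f)(y_n)\bigr)_{n\in Q}
\]
is bounded from $L^2$ to $\ell^2$, uniformly in $\rho$ and $\by$, because $H^2(U_n)\subset L^\infty(U_n)$. The contribution of the first term is a submatrix of $\mathcal{R}\mathcal{M}\mathcal{R}^*$, where $\mathcal{M}$ is the multiplier with symbol $(\mathrm{i}p_1+2)^2\chi_0\mathfrak{m}$. Since $\|\mathcal{M}\|\le C/\kappa$, the lemma is proved. \qed

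\end{document}
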